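\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title[Transport along free multiplicative Brownian motions]{On the transport along free multiplicative Brownian motions with arbitrary initial values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the von Neumann algebra generated by a free unitary Brownian motion in several variables can only decrease with time. For any tuple of initial values and any $0<s<t$, the algebra at time $t$ has a canonical trace preserving embedding into the algebra at time $s$. The embedding is the flow of the differential equation driven by Voiculescu's conjugate variables. We show that this equation is well posed, with no convexity, smallness or regularity assumption on the initial values. The flow is Lipschitz with constant $\sqrt{t/s}$, and the Fuglede--Kadison determinant of its Jacobian is given by the free Fisher information. We prove corresponding results for the free positive Brownian motion and for the free heat flow. In one variable, we recover the theorems of Biane and Zhong that the number of components of the support does not increase.
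\end{abstract}

\maketitle

\section{Introduction}
For $t>0$, let $\lambda_t$ be the probability measure on the unit circle with $\Sigma$-transform $\exp(\frac t2\frac{1+z}{1-z})$, and let $\sigma_t$ be the one on the positive half line with $\Sigma$-transform $\exp(\frac t2\frac{z+1}{z-1})$. Let $N$ be a tracial von Neumann algebra, $B\subset N$ a von Neumann subalgebra, and $X_1,\dots,X_n\in N$ arbitrary unitaries. At time $t$, the free unitary Brownian motion started at $X$ is the tuple $Y_j(t)=y_j(t)X_j$, where the $y_j(t)$ have distribution $\lambda_t$ and are free from each other and from $N$. We write
\[
M_t=W^*(B,Y_1(t),\dots,Y_n(t)).
\]
The free positive Brownian motion $X_j^{1/2}y_j(t)X_j^{1/2}$ is obtained in the same way from $\sigma_t$, and the free heat flow $X_j+\sqrt t\,S_j$ from the semicircle law.

The case $n=1$, $B=\mathbb C$ is well understood. Biane described $\lambda_t$ and $\sigma_t$ in \cite{BianeBM,BianeJFA} and the free heat flow in \cite{Biane1997}. Zhong \cite{Zhong} found the densities of $\mu\boxtimes\lambda_t$ and $\nu\boxtimes\sigma_t$ for all initial distributions. A common conclusion of \cite{Biane1997,Zhong} is that the number of components of the support never increases. The arguments use conformal maps and are confined to one variable.

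Several variables are needed in Voiculescu's theory of free entropy \cite{V5,V6}, which is built on these processes. There the distribution of $Y(t)$ evolves as if $Y(t)$ moved with a velocity given by its conjugate variables $\xi_j(t)\in M_t$. Whether this velocity has a flow is a question of free transport. Guionnet and Shlyakhtenko \cite{GS} constructed transport maps near the semicircular distribution. Their work was extended to convex potentials in \cite{DGS} and developed further in \cite{JLS}. The closest result to ours is due to Jekel \cite{Jekel}, who integrated the conjugate variables along the free heat flow when the initial distribution is a free Gibbs law with uniformly convex and semiconcave potential. Recent embedding theorems \cite{Diez,Ricci} also assume convexity or positive curvature. For general initial values the conjugate variables are not known to be continuous functions of $Y(t)$, let alone Lipschitz ones. Dabrowski solved stochastic equations with such drifts in the weak sense, that is, in a larger algebra \cite{DabPath}, and proved that $\xi_j(t)$ has a square integrable derivative for almost every $t$ \cite{DabRev}. Dabrowski and Ioana \cite{DI} obtained indecomposability results for $W^*(X+\sqrt t\,S)$.

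In this article we show that the flow always exists. For $0<s<t$ we construct trace preserving embeddings
\[
\Theta_{s,t}:M_t\longrightarrow M_s,\qquad \Theta_{s,t}|_B=\mathrm{id},\qquad \Theta_{r,s}\Theta_{s,t}=\Theta_{r,t}.
\]
Thus an exact copy of $Y(t)$ is a function of $Y(s)$ and $B$ alone, and no further noise is needed to produce it. On the unit circle, the copies $Z(t)=\Theta_{s,t}(Y(t))$ solve
\[
\dot Z_j=\tfrac i2\,\xi_j(t)(Z)\,Z_j,\qquad Z(s)=Y(s),
\]
and there is no other solution with the right distributions, even in a larger algebra (Theorem \ref{thm:flow}). The Jacobian matrix $J_{s,t}$ of $Z(t)$ with respect to $Y(s)$ is a bounded operator, and
\[
\|J_{s,t}\|\le\sqrt{t/s},\qquad \Tr\log|J_{s,t}|=\frac12\int_s^t\sum_j\|\xi_j(r)\|_2^2\,dr
\]
(Theorem \ref{thm:lip}). In one variable this gives a Lipschitz map from the support of $\mu\boxtimes\lambda_s$ onto the support of $\mu\boxtimes\lambda_t$, which contains Zhong's theorem on components.

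We prove similar results on the positive half line, for bounded invertible initial values, and on the real line (Theorems \ref{thm:pos} and \ref{thm:real}). On the real line the second formula identifies the increments of the non-microstates free entropy $\chi^*$ with logarithms of Jacobian determinants. As far as we know, these are the first transport theorems in several noncommuting variables that allow an arbitrary initial distribution. We do not decide when $\Theta_{s,t}$ is onto, or whether it preserves the generated $C^*$-algebras.

Our method does not approximate the vector field. We place all the $M_t$ in one algebra, where they move with bounded speed, and carry elements from $M_t$ to $M_s$ by parallel transport. Parallel transport is automatically multiplicative, so the only difficulty is its existence. This follows from a monotonicity formula on finite dimensional spaces of polynomials. The only analytic input is a one-sided Lipschitz bound for $\lambda_t$ or $\sigma_t$ itself, which we read off from the description in \cite{Zhong}.

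Several ingredients have classical ancestors. Transport along the heat flow goes back to \cite{OV,KM}, and parallel transport of subspaces to Kato \cite{Kato}. Lemma \ref{lem:onesided} is a free version of Hamilton's matrix Harnack inequality \cite{Hamilton}, proved by the second order Tweedie formula (see \cite{Efron}).

Section 2 collects the facts we need about $\lambda_t$ and $\sigma_t$, derivations, and parallel transport. Section 3 treats the unit circle, Section 4 the positive half line, and Section 5 the real line.

\section{Preliminaries}
A tracial von Neumann algebra carries a faithful normal tracial state $\tau$, and $\langle a,b\rangle=\tau(b^*a)$. We assume that $N$ has separable predual. Embeddings are unital, normal and trace preserving. A dot denotes a time derivative.

\subsection{The measures $\lambda_t$ and $\sigma_t$}
Let $m_t$ be the distribution of $x\in[-\pi,\pi]$ when $e^{ix}$ has distribution $\lambda_t$, or of $x\in\mathbb R$ when $e^x$ has distribution $\sigma_t$. Put $k(x)=\frac12\cot\frac x2$ in the first case and $k(x)=\frac12\coth\frac x2$ in the second.

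We use the following facts from \cite{BianeJFA} and \cite[Sections 2--4]{Zhong}. The measure $m_t$ is symmetric and its support is a compact interval. Its density $\rho_t$ is continuous, and is positive and analytic inside that interval. The $\eta$-transform of $\lambda_t$ is the inverse of
\[
\Phi_t(z)=z\exp\Big(\frac t2\frac{1+z}{1-z}\Big)\quad\text{on}\quad\Omega_t=\{|z|<1:|\Phi_t(z)|<1\}.
\]
It extends to a homeomorphism of the closed disc onto $\overline{\Omega_t}$, and $1\notin\overline{\Omega_t}$. The $\eta$-transform of $\sigma_t$ is an inverse branch of $H_t(z)=z\exp(\frac t2\frac{z+1}{z-1})$ on the upper half plane. It extends continuously to $\mathbb R$ and omits the value $1$.

Let $x_t:(0,1)\to\mathbb R$ be the quantile function of $m_t$. For $x,x'\in\supp m_t$ set
\[
\zeta_t(x)=2\,\mathrm{p.v.}\!\int k(x-x')\,dm_t(x'),\qquad
\kappa_t(x,x')=k(x-x')\big(\zeta_t(x)-\zeta_t(x')\big).
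\]
We call every $t>0$ \emph{regular}, except for $t=4$ in the case of $\lambda_t$.

\begin{lemma}\label{lem:one}
\begin{enumerate}[$(1)$]
\item Near a regular time, $(t,x)\mapsto\zeta_t(x)$ is the restriction of a smooth function. The curve $t\mapsto x_t$ is locally Lipschitz in $L^\infty(0,1)$, and $\dot x_t=\frac12\zeta_t(x_t)$ at regular times.
\item For $\lambda_t$ we have $\kappa_t\le1/t$ and $|\zeta_t|\le2/t$, and $|\zeta_t|\le8e^{-t/6}$ if $t\ge8$. For $\sigma_t$, the function $c(t)=\max\kappa_t$ is continuous and positive.
\item For regular $t$ and smooth $\varphi$ (periodic in the case of $\lambda_t$),
\begin{multline*}
\int_0^1\Big(\frac d{dt}\zeta_t(x_t)\Big)\varphi(x_t)\\
=-\frac12\iint|k'(x-x')|\,(\zeta_t(x)-\zeta_t(x'))(\varphi(x)-\varphi(x'))\,dm_t\,dm_t.
\end{multline*}
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\eta$ be the $\eta$-transform and $h_t=(1+\eta)/(1-\eta)$. For $\lambda_t$ we have $h_t(e^{ix})=2\pi\rho_t(x)+i\zeta_t(x)$. Write $z=\eta(\omega)$ and $q=tz/(1-z)^2$. For $0<|z|<1$, the inequality $|\Phi_t(z)|\le1$ reads
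\begin{equation}\label{eq:q}
|q|\le\frac{-2|z|\log|z|}{1-|z|^2}<1.
\end{equation}
Hence $|\zeta_t|\le2|z|/|1-z|^2\le2/t$. Differentiating $\Phi_t(z)=\omega$ gives
\[
\re\big(\omega h_t'(\omega)\big)=\frac2t\re\frac q{1+q}\le\frac1t.
\]
The left side is the angular derivative of $\operatorname{Im}h_t$. Letting $|\omega|\to1$, we get $\zeta_t(x)-\zeta_t(x')\le(x-x')/t$ for $x>x'$, with $\zeta_t$ extended periodically. Since $0\le k(u)\le1/u$ on $(0,\pi]$, it follows that $\kappa_t\le1/t$. If $t\ge8$, then \eqref{eq:q} gives $|z|\le\frac12$. So $\re\frac{1+z}{1-z}\ge\frac13$, whence $|z|\le e^{-t/6}$ and $|\zeta_t|\le8e^{-t/6}$.

The critical points of $\Phi_t$ are the solutions of $q=-1$. By \eqref{eq:q}, none lies in $\overline{\Omega_t}$ if $t>4$. If $t<4$, there are two simple ones, and they correspond to the end points of the support. The function $H_t$ also has exactly two critical points, which are simple and correspond to the end points. The implicit function theorem shows that the boundary values of $h_t$ are analytic in $(t,x)$ inside the support. Near an end point $e(t)$, the Morse lemma with a parameter puts them in the form $\alpha+\beta\sqrt{x-e(t)}$, with $\alpha,\beta,e$ analytic. On the support the second term gives the density and the first gives $\zeta_t$. This proves smoothness. Since $\iint\kappa_t\,dm_t\,dm_t=\int\zeta_t^2\,dm_t>0$, it also completes (2).

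Differentiating the equation for $\eta$ in $t$ gives the complex Burgers equation for $h_t$. On the boundary it yields $\partial_t\rho_t+\frac12\partial_x(\rho_t\zeta_t)=0$. By symmetry no mass crosses $x=0$, so the quantiles move with velocity $\frac12\zeta_t$. They are continuous at $t=4$, and (1) follows.

For (3), fix $\psi=\varphi(x_{t_0})\in L^\infty(0,1)$. For $t$ near $t_0$, $x_t$ is the image of $x_{t_0}$ under a smooth flow, and
\[
\int_0^1\zeta_t(x_t)\psi=\int_0^1\!\!\int_0^1k\big(x_t(\theta)-x_t(\theta')\big)\big(\psi(\theta)-\psi(\theta')\big)\,d\theta\,d\theta'.
\]
Differentiate at $t_0$ and use $k'<0$.
\end{proof}

\subsection{Derivations and conjugate variables}
In $M\bar\otimes M^{op}$ we have $(a\otimes b)(c\otimes d)=ac\otimes db$. We write $(a\otimes b)\#x=axb$. The bimodule structure on $L^2(M\bar\otimes M^{op})$ is $a\cdot U\cdot b=(a\otimes b)U$. We denote by $\Tr$ the trace $\mathrm{Tr}_n\otimes\tau\otimes\tau$ on $n\times n$ matrices over $M\bar\otimes M^{op}$, and put $\re T=\frac12(T+T^*)$.

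Let $\cA\subset M$ be a weakly dense unital $*$-subalgebra. Let $D:\cA\to\cA\otimes\cA$ be a real derivation, which means that $Dp=\sum a\otimes b$ implies $D(p^*)=\sum b^*\otimes a^*$. A \emph{conjugate variable} is an element $\xi\in L^2(M)$ with $\tau(\xi p)=(\tau\otimes\tau)(Dp)$ for all $p\in\cA$. If it exists, then it is self-adjoint, $D$ is closable, and the Leibniz rule gives
\begin{equation}\label{eq:adj}
D^*(a\otimes b)=a\xi b-(\mathrm{id}\otimes\tau)(Da)\,b-a\,(\tau\otimes\mathrm{id})(Db);
\end{equation}
see \cite{V5,V6}. Given $n$ such derivations, we write $D=(D_1,\dots,D_n)$ also for the closure, and regard $Df$ as a row vector. The bounded elements of its domain form a $*$-algebra on which the Leibniz rule holds \cite{DL,Peterson}. For a tuple $W$, we denote by $DW$ the matrix $(D_lW_j)_{j,l}$.

We also need Voiculescu's observation that free additions are harmless. Suppose that $\cA$ is generated by free subalgebras $\cA_1,\cA_2$, with $D\cA_1\subset\cA_1\otimes\cA_1$ and $D\cA_2=0$. Then a conjugate variable on $\cA_1$ is one on $\cA$, because both sides of its defining identity vanish on centered elements of $\cA_2$ and on reduced words of length at least two. If $E$ is the conditional expectation onto $W^*(\cA_1)$, then \eqref{eq:adj} gives
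\begin{equation}\label{eq:commute}
(E\otimes E)Dp=D(Ep),\qquad p\in\cA.
\end{equation}

\subsection{Parallel transport of subalgebras}
Let $(M_r)_{r>0}$ be von Neumann subalgebras of a tracial von Neumann algebra $\cM$, with conditional expectations $E_r$. A \emph{section} is an absolutely continuous curve $f$ in $L^2(\cM)$ with $f_r\in L^2(M_r)$ for every $r$. It is \emph{parallel} if $E_r\dot f_r=0$ for almost every $r$. We assume that there is a countable family of locally Lipschitz sections whose values are dense in each $L^2(M_r)$. In particular, $r\mapsto E_r$ is strongly measurable.

\begin{lemma}\label{lem:par}
Suppose that, for all $0<s<t$, the final values of parallel sections on $[s,t]$ are dense in $L^2(M_t)$. Then there are unique embeddings $\Theta_{s,t}:M_t\to M_s$ such that $\Theta_{s,t}f_t=f_s$ for every parallel section $f$. They satisfy $\Theta_{r,s}\Theta_{s,t}=\Theta_{r,t}$. For any section $g$, the curve $r\mapsto\Theta_{s,r}g_r$ is absolutely continuous, and
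\begin{equation}\label{eq:duh}
\frac d{dr}\Theta_{s,r}g_r=\Theta_{s,r}E_r\dot g_r\quad\text{a.e.}
\end{equation}
\end{lemma}
\begin{proof}
For a section $g$ we have $\frac d{dr}\|g_r\|_2^2=2\re\langle E_r\dot g_r,g_r\rangle$. So parallel sections have constant norm, and $f_t\mapsto f_s$ extends to an isometry $\Theta_{s,t}:L^2(M_t)\to L^2(M_s)$. The composition rule is immediate. Apply the same identity to $g-f$, where $f$ is parallel and $f_t$ is close to $g_t$. In the limit we obtain
\begin{equation}\label{eq:stab}
\|g_s-\Theta_{s,t}g_t\|_2\le\int_s^t\|E_r\dot g_r\|_2\,dr.
\end{equation}

Adjoints of parallel sections are parallel. Since $E_r$ is an $M_r$-bimodule map, the product of two parallel sections that are bounded in operator norm is parallel. If $f$ is self-adjoint and parallel and $z\notin\mathbb R$, then $R_r=(f_r-z)^{-1}$ is a bounded section with $\dot R=-R\dot fR$, so it is parallel too. Hence the final values of bounded parallel sections form a weakly dense unital $*$-subalgebra of $M_t$. On it $\Theta_{s,t}$ is a trace preserving $*$-homomorphism, and so it extends to an embedding.

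Absolute continuity of $\Theta_{s,r}g_r$ follows from \eqref{eq:stab}. Let $r$ be a Lebesgue point of $\gamma_u=E_u\dot g_u$. Given $\varepsilon>0$, choose a Lipschitz section $w$ with $\|w_r-\gamma_r\|_2<\varepsilon$. Applying \eqref{eq:stab} to $g_u-(u-r)w_u$ on $[r,r+h]$ gives
\[
\|\Theta_{r,r+h}g_{r+h}-g_r-h\,\Theta_{r,r+h}w_{r+h}\|_2\le\varepsilon h+o(h).
\]
By \eqref{eq:stab} again, $\Theta_{r,r+h}w_{r+h}\to w_r$ as $h\downarrow0$. This proves \eqref{eq:duh}.
\end{proof}

\section{The unit circle case}
Fix $B\subset N$ and unitaries $X_1,\dots,X_n\in N$. Let $\cM$ be the free product of $N$ and $n$ copies of $L^\infty(0,1)$. Let $x_j(t)$ be the quantile function for $\lambda_t$, placed in the $j$th copy. Set
\[
y_j(t)=e^{ix_j(t)},\qquad Y_j(t)=y_j(t)X_j,\qquad M_t=W^*(B,Y(t)).
\]
At each fixed time these are the objects of the introduction. Different times, however, are coupled by quantiles and not by Brownian increments.

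Let $\cA$ be the algebraic free product of $B$ and the algebras $\mathbb C[Y_j,Y_j^{-1}]$, where the $Y_j$ are formal unitaries. Define $\cA^+\supset\cA$ in the same way with $N$ in place of $B$. We write $p(t)$ for the value of $p$ at $Y(t)$. Since $\lambda_t$ has no atoms, evaluation is injective and $\cA^+(t)$ is weakly dense in $\cM$. Define real derivations by
\[
D_jN=0,\qquad D_jY_l=\delta_{jl}\,i\otimes Y_l.
\]
They act on $\cA^+(t)$ for each $t$. On a smooth periodic function $\varphi(x_j(t))$, the derivation $D_j$ gives the kernel
\begin{equation}\label{eq:kernel}
\big(k(x-x')-\tfrac i2\big)\big(\varphi(x)-\varphi(x')\big),\qquad x=x_j(t)\otimes1,\quad x'=1\otimes x_j(t).
\end{equation}
By Section 2.2, the conjugate variables on $\cA^+(t)$ and on $\cA(t)$ are therefore
\[
\Xi_j(t)=\zeta_t(x_j(t))\qquad\text{and}\qquad\xi_j(t)=E_t\,\Xi_j(t),
\]
respectively. Let $\Dom_t\subset L^2(M_t)$ be the domain of the closure of $D|_{\cA(t)}$. On the larger domain coming from $\cA^+(t)$, we put
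\[
\cE_t(f,g)=\langle Df,Dg\rangle,\qquad\cE_t(f)=\cE_t(f,f).
\]
On $\cA^+(t)$ we put $A_t=\sum_jD_j^*D_j$, where the adjoints are taken in $L^2(\cM)$.

At regular times, Lemma \ref{lem:one} and \eqref{eq:kernel} show that $\Xi_j(t)$ lies in the larger domain, and that
\begin{equation}\label{eq:vel}
\frac d{dt}p(t)=\frac12\sum_jD_jp(t)\#\Xi_j(t),\qquad \re D\Xi(t)=\diag(\kappa_t,\dots,\kappa_t)\le\frac1t.
\end{equation}
Here the $j$th diagonal entry is evaluated as in \eqref{eq:kernel}. For a self-adjoint tuple $W$ in the domain of $D$, define
\[
K(W)=\tfrac12DW+\tfrac i2\diag(W_j\otimes1-1\otimes W_j).
\]
The second term is skew-adjoint, so $K(W)+K(W)^*=\re DW$.

A \emph{word} is a finite string of letters $b\in B$ and $Y_j^{\pm1}$. A \emph{subword} is obtained by deleting some of the letters. We call a subspace $\cV\subset\cA$ \emph{admissible} if it is spanned by all subwords of finitely many words. A \emph{$\cV$-section} is a curve $f_r=p_r(r)$, where $r\mapsto p_r\in\cV$ is locally Lipschitz, and $C^1$ at regular times. Let $\Pi_r$ be the orthogonal projection onto $\cV(r)$.

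\begin{lemma}\label{lem:sub}
If $\cV$ is admissible, then every $\cV$-section satisfies
\begin{equation}\label{eq:sub}
(1-\Pi_r)\dot f_r=\tfrac12(1-\Pi_r)A_rf_r
\end{equation}
at regular times.
\end{lemma}
\begin{proof}
Let $p$ be a word. Then $D_jp$ is a linear combination of tensors $a\otimes b$, where $a$ is an initial segment of $p$ and $b$ is the remaining final segment. Apply \eqref{eq:adj} to each of them. The terms $a\Xi_jb$ add up to $2\frac d{dr}p(r)$ by \eqref{eq:vel}. Each of the other terms is a scalar multiple of $p$ with a segment deleted, so it belongs to $\cV(r)$. The contribution of $\dot p_r$ also belongs to $\cV(r)$.
\end{proof}

The next estimate is the basis of all our results. It does not depend on $\cV$ or on $X$.

\begin{lemma}\label{lem:energy}
Let $f$ be a $\cV$-section on $[s,t]$ with $\Pi_r\dot f_r=0$ at regular times. Then
\[
s\,\cE_s(f_s)+4\int_s^tr\,\|\dot f_r\|_2^2\,dr\le t\,\cE_t(f_t).
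\]
\end{lemma}
\begin{proof}
At regular times we have
\begin{equation}\label{eq:comm}
\frac d{dr}(Df_r)=D\dot f_r-(Df_r)\,K(\Xi(r)).
\end{equation}
Indeed, derivatives of the coefficients of $p_r$ contribute equally to both sides. For fixed $p$, both $D\frac d{dr}p(r)-\frac d{dr}Dp(r)$ and $Dp(r)K(\Xi)$ are derivations in $p$ that vanish on $B$. For $p=Y_j$, their $l$th entries are both equal to
\[
\tfrac i2(1\otimes Y_j)D_l\Xi_j-\tfrac12\delta_{jl}\big(\Xi_j\otimes Y_j-1\otimes\Xi_jY_j\big).
\]
This proves \eqref{eq:comm}.

By \eqref{eq:sub} we have $\dot f_r=\frac12(1-\Pi_r)A_rf_r$. Hence $\cE_r(\dot f_r,f_r)=\langle\dot f_r,A_rf_r\rangle=2\|\dot f_r\|_2^2$. With \eqref{eq:comm} and \eqref{eq:vel}, this gives
\[
\frac d{dr}\cE_r(f_r)=4\|\dot f_r\|_2^2-\big\langle(Df_r)\re D\Xi(r),Df_r\big\rangle\ge4\|\dot f_r\|_2^2-\frac1r\cE_r(f_r).
\]
The function $\cE_r(f_r)$ is Lipschitz on $[s,t]$. Multiply by $r$ and integrate.
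\end{proof}

\begin{prop}\label{prop:exist}
Let $p\in\cA$ and $0<s<t$. There is a parallel section $f$ on $[s,t]$ with $f_t=p(t)$, $f_s\in\Dom_s$ and $s\cE_s(f_s)\le t\cE_t(p(t))$. Moreover, there are $\cV$-sections $F^m$, with $\cV$ depending on $m$, such that $F^m_t=p(t)$ and $\int_s^t\|\dot F^m_r-\dot f_r\|_2^2\,dr\to0$.
\end{prop}
\begin{proof}
Using a countable weakly dense $*$-subring of $B$, choose admissible spaces $p\in\cV_1\subset\cV_2\subset\cdots$ such that $\bigcup_d\cV_d(r)$ is dense in $L^2(M_r)$ for every $r$. In a basis of $\cV_d$, the condition $\Pi_r\dot f_r=0$ is a linear differential equation. Its coefficients are bounded on $[s,t]$ and continuous at regular times, because the Gram matrix of the basis is continuous and invertible. Let $f^d$ be the solution with $f^d_t=p(t)$.

By Lemma \ref{lem:energy}, the derivatives $\dot f^d$ are bounded in $L^2([s,t];L^2(\cM))$. By weak compactness and Mazur's lemma, there are convex combinations $F^m$ of $\{f^d:d\ge m\}$ whose derivatives converge in this space. Then $F^m$ converges uniformly to a section $f$ with $f_t=p(t)$. For $m\ge d$, the vector $\dot F^m_r$ is orthogonal to $\cV_d(r)$. Hence so is $\dot f_r$ for almost every $r$, and $f$ is parallel. Finally, $s\cE_s(F^m_s)\le t\cE_t(p(t))$ by convexity, and this bound passes to the limit because $D$ is closed.
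\end{proof}

We now say what it means to solve the equation of the introduction. Let $P$ be any tracial von Neumann algebra containing $B$. A \emph{solution} on $[s,t]$ is a curve $Z(r)\in P^n$, absolutely continuous in $L^2$, with two properties. First, for every $r$ there is an embedding $\iota_r:M_r\to P$ that fixes $B$ and sends $Y(r)$ to $Z(r)$. Second,
\begin{equation}\label{eq:ode}
\dot Z_j(r)=\tfrac i2\,\iota_r(\xi_j(r))\,Z_j(r)\quad\text{a.e.}
\end{equation}
The first property says that $Z(r)$ has the same distribution over $B$ as $Y(r)$. It is needed for the right side of \eqref{eq:ode} to make sense.

\begin{thm}\label{thm:flow}
For $0<s\le t$ there are embeddings $\Theta_{s,t}:M_t\to M_s$ with the following properties.
\begin{enumerate}[$(1)$]
\item $\Theta_{s,t}$ fixes $B$, and $\Theta_{r,s}\Theta_{s,t}=\Theta_{r,t}$.
\item $Z(r)=\Theta_{s,r}(Y(r))$, $r\ge s$, is a solution of \eqref{eq:ode} in $M_s$.
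\item Every solution on $[s,t]$, in any algebra $P$, satisfies $\iota_t=\iota_s\Theta_{s,t}$.
\item If $f\in\Dom_t$, then $\Theta_{s,t}f\in\Dom_s$ and $s\,\cE_s(\Theta_{s,t}f)\le t\,\cE_t(f)$.
\end{enumerate}
\end{thm}
\begin{proof}
Proposition \ref{prop:exist} allows us to apply Lemma \ref{lem:par}. The constant sections $b\in B$ are parallel, so (1) holds. Part (4) holds for $f\in\cA(t)$ by the same proposition, and in general by closure. Since $E_r\dot Y_j(r)=\frac i2\xi_j(r)Y_j(r)$, part (2) follows from \eqref{eq:duh}.

Let $Z$ be any solution and $p\in\cA$. By the Leibniz rule and \eqref{eq:vel},
\[
\frac d{dr}\iota_r(p(r))=\frac12\,\iota_r\Big(\sum_jD_jp(r)\#\xi_j(r)\Big)=\iota_r\Big(E_r\frac d{dr}p(r)\Big).
\]
Hence $\frac d{dr}\iota_r(F_r)=\iota_r(E_r\dot F_r)$ for every $\cV$-section $F$. Take $f$ and $F^m$ from Proposition \ref{prop:exist}. Since $E_r\dot f_r=0$,
\[
\|\iota_t(p(t))-\iota_s(F^m_s)\|_2\le\int_s^t\|\dot F^m_r-\dot f_r\|_2\,dr\longrightarrow0.
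\]
As $F^m_s\to\Theta_{s,t}p(t)$, this proves (3).
\end{proof}

By (3), the maps $\Theta_{s,t}$ do not depend on the way we coupled different times. We turn to their regularity. For the free heat flow and the liberation process, the analogue of the next lemma is due to Dabrowski \cite{DabRev}, who used time reversal.

\begin{lemma}\label{lem:sob}
For almost every $r$ we have $\xi_j(r)\in\Dom_r$, and $\int_s^t\cE_r(\xi_j(r))\,dr<\infty$ for $0<s<t$.
\end{lemma}
\begin{proof}
Write $g_r=\Xi_j(r)$. At regular times,
\begin{equation}\label{eq:back}
\langle\dot g_r,F\rangle=-\tfrac12\cE_r(g_r,F),\qquad F\in\cA^+(r).
\end{equation}
For a Laurent polynomial $F$ in $y_j(r)$ this is Lemma \ref{lem:one}(3), because $|k-\frac i2|^2=|k'|$. The general case follows from \eqref{eq:commute}.

Let $\cV$ be admissible and $f_r=\Pi_rg_r$. This is a $\cV$-section on each interval of regular times. Differentiate $\|f_r\|_2^2=2\re\langle g_r,f_r\rangle-\|f_r\|_2^2$. Since $g_r-f_r$ is orthogonal to $\cV(r)$, \eqref{eq:back} and \eqref{eq:sub} give
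\begin{align*}
\frac d{dr}\|f_r\|_2^2&=2\re\langle\dot g_r,f_r\rangle+2\re\langle g_r-f_r,\dot f_r\rangle\\
&=-\re\cE_r(g_r,f_r)+\re\cE_r(g_r-f_r,f_r)=-\cE_r(f_r).
\end{align*}
Integrating separately on the two sides of $r=4$, we get $\int_s^t\cE_r(f_r)\,dr\le2\sup_{[s,t]}\|g_r\|_2^2$. As $\cV$ increases, $f_r\to\xi_j(r)$ in $L^2$. The assertion follows from Fatou's lemma and the closedness of $D$.
\end{proof}

\begin{lemma}\label{lem:onesided}
For almost every $r$ we have $\re D\xi(r)\le1/r$.
\end{lemma}
\begin{proof}
Fix a regular $r$ with all $\xi_j(r)\in\Dom_r$. Put $\Gamma_j=\Xi_j-\xi_j$. These elements are bounded, self-adjoint and orthogonal to $M_r$. For $a,b,c,d\in\cA(r)$,
\begin{align*}
\langle a\Gamma_jb,c\Gamma_ld\rangle&=\tau(\Xi_l\,c^*a\Gamma_jbd^*)=(\tau\otimes\tau)D_l(c^*a\Gamma_jbd^*)\\
&=\langle(a\otimes b)D_l\Gamma_j,\,c\otimes d\rangle.
\end{align*}
The first equality holds because $\xi_l\in M_r$ and $\Gamma_j\perp M_r$. For the last one, note that every term in which $D_l$ falls on $c^*a$ or $bd^*$ contains the trace of $\Gamma_j$ against an element of $M_r$, and so vanishes.

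Let $Q=(E_r\otimes E_r)D\Gamma$. We have shown that $\langle UQ,U\rangle=\|\sum_jU_j\#\Gamma_j\|_2^2$ for all rows $U$ with entries in $\cA(r)\otimes\cA(r)$. By the Kaplansky density theorem,
\begin{equation}\label{eq:Q}
Q=(E_r\otimes E_r)D\Xi-D\xi\ge0.
\end{equation}
Take real parts and use \eqref{eq:vel}.
\end{proof}

Let $Z(t)=\Theta_{s,t}(Y(t))$. By Theorem \ref{thm:flow}(4), we can define a matrix $J_{s,t}$ over $L^2(M_s\bar\otimes M_s^{op})$ by
\[
D_lZ_j(t)=(i\otimes Z_j(t))\,(J_{s,t})_{jl}.
\]

\begin{thm}\label{thm:lip}
The matrix $J_{s,t}$ is bounded and injective, and
\[
\|J_{s,t}\|\le\sqrt{\frac ts},\qquad\Tr\log|J_{s,t}|=\frac12\int_s^t\sum_j\|\xi_j(r)\|_2^2\,dr.
\]
\end{thm}
\begin{proof}
Write $J=J_{s,r}$. Let $\Theta$ denote $\Theta_{s,r}$, and also $\Theta_{s,r}\otimes\Theta_{s,r}$ applied entrywise. Products are taken in the $*$-algebra of operators affiliated with $M_n(M_s\bar\otimes M_s^{op})$. The Leibniz rule gives the chain rule
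\begin{equation}\label{eq:chain}
D(\Theta f)=\Theta(Df)\,J
\end{equation}
for $f\in\cA(r)$. It extends to $f\in\Dom_r$. Indeed, along an approximating sequence the left side converges in $L^2$ by Theorem \ref{thm:flow}(4), and the right side converges in $L^1$.

By Lemma \ref{lem:sob} and Theorem \ref{thm:flow}(4), $\dot Z_j=\frac i2\Theta(\xi_jY_j)$ lies in $\Dom_s$ for almost every $r$, and $\|D\dot Z_j\|_2$ is integrable on $[s,t]$. Since $D$ is closed, $DZ(r)$ is absolutely continuous in $L^2$, with derivative $D\dot Z(r)$. The curve $Z(r)$ is Lipschitz in operator norm, so $J$ is absolutely continuous in $L^2$ as well. Applying $D$ to \eqref{eq:ode} and using \eqref{eq:chain}, we find
\[
\dot J=\Theta\big(K(\xi(r))\big)\,J,\qquad J_{s,s}=1.
\]
Therefore $J^*J$ is absolutely continuous in $L^1$, and Lemma \ref{lem:onesided} gives
\[
\frac d{dr}(J^*J)=J^*\,\Theta(\re D\xi)\,J\le\frac1rJ^*J.
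\]
So $r^{-1}J^*J$ is non-increasing, which is the norm bound.

For $\varepsilon>0$ we now have
\[
\frac d{dr}\Tr\log(J^*J+\varepsilon)=\Tr\Big(\Theta(\re D\xi)\,J(J^*J+\varepsilon)^{-1}J^*\Big).
\]
The right side is bounded in modulus by $\|D\xi(r)\|_1$, which is integrable on $[s,t]$. Hence $\Tr\log(J^*J+\varepsilon)$ stays bounded below as $\varepsilon\downarrow0$, and $J$ is injective for every $r$. In a finite algebra it then has dense range, so $J(J^*J+\varepsilon)^{-1}J^*\to1$ strongly. Dominated convergence gives $2\Tr\log|J_{s,t}|=\int_s^t\re\Tr D\xi(r)\,dr$. Finally, $\Tr D\xi=\sum_j(\tau\otimes\tau)(D_j\xi_j)=\sum_j\|\xi_j\|_2^2$.
\end{proof}

\begin{cor}\label{cor:one}
Let $\mu$ be a probability measure on the unit circle and $0<s<t$. There is a map $T$ from $\supp(\mu\boxtimes\lambda_s)$ onto $\supp(\mu\boxtimes\lambda_t)$ which carries the first measure to the second and satisfies
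\[
|T(a)-T(b)|\le\sqrt{t/s}\,|a-b|.
\]
In particular, the support at time $t$ has at most as many components as the support at time $s$.
\end{cor}
\begin{proof}
Take $n=1$, $B=\mathbb C$ and $X_1$ with distribution $\mu$. Then $Z(t)=T(Y(s))$ for a Borel function $T$. On $\Dom_s$, the derivation $D$ is given off the diagonal by the kernel $ib\,(f(a)-f(b))/(a-b)$. Thus $|J_{s,t}|=|T(a)-T(b)|/|a-b|$, and the inequality holds for almost every pair $(a,b)$. So $T$ has a Lipschitz version on the support. A continuous map sends the support of a measure on a compact space onto the support of its image.
\end{proof}

\begin{cor}\label{cor:infty}
As $t\to\infty$, the tuple $\Theta_{s,t}(Y(t))$ converges in operator norm to $n$ Haar unitaries in $M_s$ which are free from each other and from $B$. In particular, $B*L(\mathbb F_n)$ embeds in $M_s$.
\end{cor}
\begin{proof}
By Lemma \ref{lem:one}(2) and \eqref{eq:ode}, $\|\dot Z_j(t)\|\le4e^{-t/6}$ for $t\ge8$. The distribution of the limit is as stated because $\lambda_t$ tends to the Haar measure.
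\end{proof}

\begin{rmk}
The embedding in Corollary \ref{cor:infty} need not be onto, even if $B=\mathbb C$. By \cite{MIP}, there are unitaries $X_1,\dots,X_n$ that generate an algebra which is not Connes embeddable. Embeddable distributions form a closed set, so $M_s$ is not embeddable for small $s$. In this example $M_s$ is not a free group factor, and Theorem \ref{thm:flow} applies to a distribution that has no matrix model at all.
\end{rmk}

\begin{rmk}
The construction of the embeddings applies to the liberation process of \cite{V6}. Let $X_j=1$, and let $C_1,\dots,C_n\subset N$ be von Neumann subalgebras. Use words in the letters $b\in B$ and $\ell=Y_jcY_j^{-1}$, $c\in C_j$. Since $D_j\ell=i(1\otimes\ell-\ell\otimes1)$, the proofs of Lemmas \ref{lem:sub} and \ref{lem:energy} and of Proposition \ref{prop:exist} are unchanged. By Lemma \ref{lem:par}, the algebra generated by $B$ and the $y_j(t)C_jy_j(t)^*$ embeds, over $B$, in the corresponding algebra at any time $s\in(0,t)$.
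\end{rmk}

\section{The positive half line case}
Now let $X_1,\dots,X_n\in N$ be positive and invertible. Let $x_j(t)$ be the quantile function for $\sigma_t$ in the $j$th free copy of $L^\infty(0,1)$, and set
\[
y_j(t)=e^{x_j(t)},\qquad Y_j(t)=X_j^{1/2}y_j(t)X_j^{1/2},\qquad M_t=W^*(B,Y(t)).
\]
The algebras $\cA\subset\cA^+$ consist of polynomials in self-adjoint variables $Y_j$ with coefficients in $B$ and $N$. We use the free difference quotients, $D_jN=0$ and $D_jY_l=\delta_{jl}1\otimes1$. The new feature is that the energy carries a weight:
\[
G=G_t=\diag\big(Y_j(t)\otimes Y_j(t)\big),\qquad\cE_t(f,g)=\langle(Df)G,Dg\rangle,
\]
and $A_tf=\sum_jD_j^*((D_jf)G_{jj})$. The weight is positive, and $G_t^{\pm1}$ is locally bounded in $t$.

Put $R_j=X_j^{1/2}\otimes X_j^{1/2}$. The free difference quotient with respect to $y_j$ is $D_j^yf=(D_jf)R_j$. Since $2a/(a-b)=1+(a+b)/(a-b)$, its conjugate variable is $y_j^{-1}(\zeta_t(x_j)+1)$. We also have
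\[
(\tau\otimes\tau)(D_jf)=(\tau\otimes\tau)D^y_j\big(X_j^{-1/2}fX_j^{-1/2}\big).
\]
So the conjugate variables for $D_j$ on $\cA^+(t)$ and $\cA(t)$ are
\[
\Xi_j=X_j^{-1/2}y_j^{-1}\big(\zeta_t(x_j)+1\big)X_j^{-1/2}\qquad\text{and}\qquad\xi_j=E_t\Xi_j.
\]
By Lemma \ref{lem:one}, the velocity $V_j=\dot Y_j$ and its projection $v_j=E_tV_j$ are
\[
V_j=\tfrac12(Y_j\Xi_jY_j-Y_j),\qquad v_j=\tfrac12(Y_j\xi_jY_j-Y_j).
\]
We define solutions as in Section 3, with \eqref{eq:ode} replaced by
\begin{equation}\label{eq:ode2}
\dot Z_j(r)=\iota_r(v_j(r)).
\end{equation}
With $c$ as in Lemma \ref{lem:one}(2), let $L(s,t)=\exp(\frac12\int_s^tc(r)\,dr)$. This constant does not depend on $n$, $B$ or $X$.

For a self-adjoint tuple $W$ in the domain of $D$, the role of $\re DW$ is taken by
\[
\cL(W)=(DW)G+G(DW)^*-\diag(W_j\otimes Y_j+Y_j\otimes W_j).
\]

\begin{lemma}\label{lem:pos}
\begin{enumerate}[$(1)$]
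\item We have $\cL(V(r))\le c(r)G_r$, and \eqref{eq:sub} holds for admissible $\cV$.
\item Every $\cV$-section with $\Pi_r\dot f_r=0$ satisfies
\[
\cE_s(f_s)+4\int_s^t\|\dot f_r\|_2^2\,dr\le L(s,t)^2\,\cE_t(f_t).
\]
\item For almost every $r$ we have $v_j(r),\xi_j(r)\in\Dom_r$ and $\cL(v(r))\le c(r)G_r$. The function $\cE_r(v_j(r))$ is locally integrable.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We have $G_{jj}=R_j(y_j\otimes y_j)R_j$ and $D_jV_j=R_j(D_j^y\dot y_j)R_j^{-1}$, where $\dot y_j=\frac12y_j\zeta_r(x_j)$. Write $a=e^x$, $b=e^{x'}$, $\zeta=\zeta_r(x)$ and $\zeta'=\zeta_r(x')$, with $x,x'$ as in \eqref{eq:kernel}. Then $\cL(V)$ is diagonal, with entries
\[
R_j\,ab\Big(\frac{a\zeta-b\zeta'}{a-b}-\frac{\zeta+\zeta'}2\Big)R_j=R_j\,ab\,\kappa_r(x,x')\,R_j\le c(r)G_{jj}.
\]
For a word $p$, the tensor $(D_jp)G_{jj}$ is a sum of terms $p'Y_j\otimes Y_jp''$ with $p=p'Y_jp''$. Apply \eqref{eq:adj}. The terms containing $\Xi_j$ add up to $\sum_jD_jp\#(2V_j+Y_j)$, which is $2\frac d{dr}p(r)$ plus a multiple of $p(r)$. In each of the other terms at least one of the two displayed copies of $Y_j$ is removed, and what remains is a multiple of a subword of $p$. This gives \eqref{eq:sub}.

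(2) The identity \eqref{eq:comm} becomes $\frac d{dr}Df_r=D\dot f_r-(Df_r)DV$, as one checks on $f=Y_j$. Also $\dot G=\diag(V_j\otimes Y_j+Y_j\otimes V_j)$. As in Lemma \ref{lem:energy}, we obtain
\[
\frac d{dr}\cE_r(f_r)=4\|\dot f_r\|_2^2-\langle(Df_r)\cL(V),Df_r\rangle\ge4\|\dot f_r\|_2^2-c(r)\cE_r(f_r).
\]
Multiply by $L(s,r)^2\ge1$ and integrate.

(3) In terms of $D^y$, the form $\cE_r$ has weights $y_j\otimes y_j$, and $ab/(a-b)^2=|k'(x-x')|$. So Lemma \ref{lem:one}(3) and \eqref{eq:commute} show that $\zeta_r(x_j(r))$ satisfies \eqref{eq:back}. Since $\cE_r(ufw,F)=\cE_r(f,u^*Fw^*)$ for $u,w\in N$, so does
\[
g_r=X_j^{-1/2}\zeta_r(x_j(r))X_j^{1/2}.
\]
The proof of Lemma \ref{lem:sob} used only \eqref{eq:back} and \eqref{eq:sub}. It shows that $E_rg_r\in\Dom_r$ for almost every $r$, with locally integrable energy. As $V_j=\frac12Y_jg_r$, the same holds for $v_j=\frac12Y_jE_rg_r$. Since $Y_j^{-1}\in\Dom_r$, we also have $\xi_j\in\Dom_r$.

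The computation in Lemma \ref{lem:onesided} applies to any real derivations with bounded conjugate variables. So \eqref{eq:Q} holds, with $\Gamma_j=\Xi_j-\xi_j$. Now $V_j-v_j=\frac12Y_j\Gamma_jY_j$, and $E_r\otimes E_r$ annihilates every term in which $\Gamma_j$ is not differentiated. Thus $(E_r\otimes E_r)D(V-v)=\frac12GQ$, and
\[
(E_r\otimes E_r)\cL(V)-\cL(v)=GQG\ge0.
\]
Together with (1), this gives $\cL(v)\le c(r)G$.
\end{proof}

\begin{thm}\label{thm:pos}
For $0<s\le t$ there are embeddings $\Theta_{s,t}:M_t\to M_s$ which satisfy $(1)$--$(3)$ of Theorem \ref{thm:flow} for the equation \eqref{eq:ode2}. They map $\Dom_t$ into $\Dom_s$, and $\cE_s(\Theta_{s,t}f)\le L(s,t)^2\cE_t(f)$. The Jacobian $J_{s,t}=D(\Theta_{s,t}Y(t))$ is bounded and injective, and
\[
\big\|\Theta_{s,t}(G_t)^{-1/2}J_{s,t}\,G_s^{1/2}\big\|\le L(s,t),\qquad
\Tr\log|J_{s,t}|=\int_s^t\sum_j\tau(\xi_j(r)v_j(r))\,dr.
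\]
\end{thm}
\begin{proof}
The proofs of Proposition \ref{prop:exist} and Theorem \ref{thm:flow} carry over with two substitutions. Lemma \ref{lem:pos}(2) replaces Lemma \ref{lem:energy}, and $E_r\frac d{dr}p(r)=\sum_jD_jp\#v_j$ replaces the corresponding formula with $\frac12\xi_j$. This proves the first two assertions.

The chain rule \eqref{eq:chain} and the absolute continuity of $J=J_{s,r}$ follow as in Theorem \ref{thm:lip}, by Lemma \ref{lem:pos}(3). Now $\dot J=\Theta(Dv)J$. Put $H=\Theta(G_r)^{-1}$. It is Lipschitz in operator norm, with
\[
\dot H=-H\,\Theta\big(\diag(v_j\otimes Y_j+Y_j\otimes v_j)\big)H.
\]
Hence
\[
\frac d{dr}(J^*HJ)=J^*H\,\Theta(\cL(v))\,HJ\le c(r)\,J^*HJ.
\]
Integration gives $J_{s,t}^*\Theta_{s,t}(G_t)^{-1}J_{s,t}\le L(s,t)^2G_s^{-1}$, which is the norm bound. The last paragraph of the proof of Theorem \ref{thm:lip} applies with $2Dv$ in place of $D\xi$, and $\Tr Dv=\sum_j\tau(\xi_jv_j)$.
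\end{proof}

\begin{cor}
Let $\nu$ be a probability measure with compact support in $(0,+\infty)$, and let $0<s<t$. There is a map $T$ from $\supp(\nu\boxtimes\sigma_s)$ onto $\supp(\nu\boxtimes\sigma_t)$ which carries the first measure to the second and satisfies
\[
\frac{|T(a)-T(b)|}{\sqrt{T(a)T(b)}}\le L(s,t)\,\frac{|a-b|}{\sqrt{ab}}.
\]
\end{cor}
\begin{proof}
Argue as in Corollary \ref{cor:one}. Here $J_{s,t}$ is the kernel $(T(a)-T(b))/(a-b)$.
\end{proof}

\section{The real line case}
Finally, let $X_1,\dots,X_n\in N$ be self-adjoint, and let $S_1,\dots,S_n$ be a standard semicircular family free from $N$. Set $Y_j(t)=X_j+\sqrt t\,S_j$ and $M_t=W^*(B,Y(t))$. Let $D$ be the free difference quotient, $\cE_t(f)=\|Df\|_2^2$, and let $\xi_j(t)$ be the conjugate variables of $Y(t)$ relative to $B$. Recall from \cite{V5} that the free Fisher information is $\Phi^*(Y(t):B)=\sum_j\|\xi_j(t)\|_2^2$, and that the non-microstates free entropy satisfies
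\[
\chi^*(Y(t):B)-\chi^*(Y(s):B)=\frac12\int_s^t\Phi^*(Y(r):B)\,dr.
\]

\begin{thm}\label{thm:real}
For $0<s\le t$ there are embeddings
\[
\Theta_{s,t}:W^*(B,X+\sqrt t\,S)\longrightarrow W^*(B,X+\sqrt s\,S)
\]
which satisfy $(1)$--$(4)$ of Theorem \ref{thm:flow} for the equation $\dot Z_j(r)=\frac12\iota_r(\xi_j(r))$. The Jacobian $J_{s,t}=D(\Theta_{s,t}Y(t))$ is bounded and injective, and
\[
\|J_{s,t}\|\le\sqrt{t/s},\qquad\Tr\log|J_{s,t}|=\chi^*(Y(t):B)-\chi^*(Y(s):B).
\]
As $t\to\infty$, the tuple $t^{-1/2}\Theta_{s,t}Y(t)$ converges in operator norm to a semicircular family free from $B$.
\end{thm}
\begin{proof}
The conjugate variables relative to $N$ are $\Xi_j(r)=S_j/\sqrt r$. Thus $\dot Y_j=\frac12\Xi_j$ and $D\Xi=r^{-1}\cdot1$, so \eqref{eq:vel} holds with equality. For a word $p$, the tensor $D_jp$ is a sum of terms $p'\otimes p''$ with $p=p'Y_jp''$, so \eqref{eq:adj} gives Lemma \ref{lem:sub} as before. The identity \eqref{eq:comm} holds with $K(W)=\frac12DW$. Moreover,
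\[
\cE_r(\Xi_j,F)=r^{-1}\langle1\otimes1,D_jF\rangle=r^{-1}\langle\Xi_j,F\rangle,\qquad\dot\Xi_j=-\Xi_j/(2r),
\]
which is \eqref{eq:back}. These are the only identities specific to the circle that entered Theorems \ref{thm:flow} and \ref{thm:lip}. Their proofs therefore apply, with $1\otimes1$ in place of $i\otimes Y_j$.

For the last assertion, note that $\xi_j(r)=(Y_j(r)-E_rX_j)/r$. Hence
\[
\frac d{dr}\big(r^{-1/2}Z_j(r)\big)=-\tfrac12r^{-3/2}\,\Theta_{s,r}(E_rX_j).
\]
The right side is integrable at infinity in operator norm, and $r^{-1/2}Y(r)\to S$.
\end{proof}

\begin{rmk}
The constant $\sqrt{t/s}$ cannot be improved. For $X=0$ we have $\Theta_{s,t}Y(t)=\sqrt{t/s}\,Y(s)$.
\end{rmk}

\end{document}
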